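# The isomorphism problem for right-angled Hecke–von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Hecke–von Neumann algebras $\mathcal N_q(W)$ deform the group von Neumann algebra of a Coxeter group $W$. For almost all right-angled Coxeter groups they are classified completely: within this class, the $\mathrm{II}_1$ summand of $\mathcal N_q(W)$ determines the Coxeter system and each parameter $q_s$ up to inversion, even up to stable isomorphism. A combinatorial criterion is also given under which a constant parameter $q$ can be recovered. It applies to a group with nine generators, whose group factor is thereby deformed through pairwise non-isomorphic $\mathrm{II}_1$ factors.

## 1 Introduction

Let $(W,S)$ be a right-angled Coxeter system with $S$ finite, and let $q=(q_s)_{s\in S}$ be a family of positive real numbers. The Hecke algebra acts on $\ell^2(W)$ through the self-adjoint operators

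$$T_s\delta_w=\begin{cases}\delta_{sw}&\text{if }\ell(sw)>\ell(w)\\ \delta_{sw}+c_s\delta_w&\text{if }\ell(sw)<\ell(w)\end{cases}\qquad c_s=q_s^{1/2}-q_s^{-1/2}.\tag{1.0.1}$$

They generate the *Hecke–von Neumann algebra* $\mathcal N_q(W)$, introduced by Dymara [Dym06] in order to compute the $L^2$-cohomology of buildings (see also [Dav08, Ch. 19]). For $q=1$ this is the group von Neumann algebra $L(W)$.

Its center was computed by Garncarek [Gar16] for constant $q$ and by Raum and Skalski [RS23] in general. If $(W,S)$ is irreducible and $\#S\geq3$, then

$$\mathcal N_q(W)=\mathcal F_q(W)\oplus(\text{a finite-dimensional algebra})$$

with $\mathcal F_q(W)$ a $\mathrm{II}_1$ factor. This leaves the isomorphism problem: *does the factor $\mathcal F_q(W)$ depend on $q$, and when are two of these factors isomorphic?* Replacing one $q_s$ by $q_s^{-1}$ changes nothing, so the most one can hope to recover is the Coxeter system together with the sets $\{q_s,q_s^{-1}\}$.

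There are reasons to doubt that the parameters can be recovered at all. As an abstract $*$-algebra, a right-angled Hecke algebra is isomorphic to $\mathbb C[W]$, and only its trace depends on $q$. For free products of groups of order two, the factors $\mathcal F_q(W)$ are interpolated free group factors, and the question becomes the free group factor problem [Gar16]. The corresponding question for Hecke $C^*$-algebras has been studied in [CKL21], and by means of $K$-theory in [RS22], but these invariants do not survive the passage to von Neumann algebras.

On the other hand, $\mathcal N_q(W)$ is a graph product of two-dimensional algebras, and strong rigidity theorems for graph products were obtained in [CDD25], [BCC24], [DV25] and [HI25]. These are the results closest to ours. They recover vertex algebras that are *diffuse*, by locating them with Popa's intertwining technique. A two-dimensional subalgebra cannot be located in this way, since a $\mathrm{II}_1$ factor contains projections of every trace and any two of equal trace are conjugate. We know of no earlier example of a Coxeter group whose factors $\mathcal F_q(W)$ were shown to determine $q$.

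Our main result (theorem 3.4.2) solves the isomorphism problem for a class of Coxeter systems that we call *generic*. It is defined by a finite extension property, and the proportion of generic systems among the right-angled systems on $n$ given generators tends to $1$.

**Theorem.** *Let $(W,S)$ and $(W',S')$ be generic right-angled Coxeter systems. Then $\mathcal F_q(W)$ and $\mathcal F_{q'}(W')$ are stably isomorphic if and only if there is an isomorphism $\varphi$ of the Coxeter systems with $q'_{\varphi(s)}\in\{q_s,q_s^{-1}\}$ for all $s\in S$.*

For constant parameters a much weaker hypothesis suffices to recover $q^{\pm1}$ (theorem 3.3.2), and it is satisfied by a group with nine generators (example 3.3.3). We make no claim about groups that satisfy neither hypothesis, such as free products of groups of order two, or about Coxeter groups that are not right-angled.

The idea is to obtain the algebra generated by $T_s$ as a relative commutant. Call a prime subfactor *closed* if it equals its relative bicommutant. We show that closed factors come from parabolic subgroups. If $P\subseteq N$ are closed and $P'\cap N$ is two-dimensional, then the ratio of the traces of its two minimal projections is unaffected by amplification, and in suitable positions it equals $q_s$.

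We now describe the contents in more detail. Section 2 treats embeddings of arbitrary finite factors into $\mathcal N_q(W)$. After the preliminaries of 2.1, we attach to such an embedding a subset of $S$ in 2.2. The arguments there are the usual ones for amalgamated free products and graph products (cf. [IPP08], [BCC24]), and we include them for completeness. In 2.3 we prove that an embedding involving all of $S$ has amenable commutant. This is Ozawa's method [Oza04], [Oza06], applied to Klisse's embedding [Kli23] of the Hecke algebra into a boundary crossed product.

Section 3 contains the new invariant. Closed factors are described in 3.1, and the trace ratios are computed in 3.2. Constant parameters are treated in 3.3. In 3.4 we reconstruct a generic Coxeter system and its parameters from the closed factors.

## 2 Embeddings into Hecke–von Neumann algebras

### 2.1 Basic definitions and some known facts

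Throughout, $(W,S)$ is a right-angled Coxeter system with $S$ finite and $q\in\mathbb R_{>0}^S$.

**2.1.1 Terminology.** The *Coxeter graph* has vertex set $S$ and joins two generators if they do not commute. A subset $I\subseteq S$ is *connected* if it spans a connected subgraph, and *large* if moreover $\#I\ge3$. We put

$$I^\perp=\{s\in S-I: st=ts\text{ for all }t\in I\}.$$

If $A$ is connected and $\emptyset\neq I\subsetneq A$, then $I\cup(I^\perp\cap A)\neq A$.

**2.1.2 Notation.** Write $M=\mathcal N_q(W)$, and $T_w=T_{s_1}\cdots T_{s_r}$ for a reduced expression $w=s_1\cdots s_r$. The vector $\delta_1$ defines a faithful normal trace $\tau$, and $T_w\mapsto\delta_w$ identifies $L^2(M)$ with $\ell^2(W)$.

For $I\subseteq S$, the $T_s$ with $s\in I$ generate a subalgebra $M_I\cong\mathcal N_{q|_I}(W_I)$. The trace-preserving expectation $E_I$ onto $M_I$ kills the $T_w$ with $w\notin W_I$. If $J\subseteq I^\perp$, then $M_{I\cup J}=M_I\bar\otimes M_J$ with the product trace. The two minimal projections of $M_{\{s\}}$ have traces $1/(1+q_s)$ and $q_s/(1+q_s)$.

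We write $\mathbb M(N)=\bigcup_n\mathrm{Mat}_n(N)$ for the finite matrices over an algebra $N$. The maps $E_I$ are applied to matrices entrywise, and $\mathrm{Tr}$ denotes the unnormalized trace on $\mathbb M(M)$.

**2.1.3 Theorem** ([Gar16], [RS23], [Dyk93], [CKL21]).

(i) *If $I$ is large, there is a central projection $z_I\in M_I$ such that $M_Iz_I$ is a non-amenable $\mathrm{II}_1$ factor and $M_I(1-z_I)$ is finite-dimensional. For constant $q$, the latter has dimension at most one.*

(ii) *If $I$ is connected and $\#I=2$, then $M_I$ is of type I. For constant $q$ it has at most one minimal projection.*

The decomposition in (i) is the main theorem of [Gar16] and [RS23]. Non-amenability is proved in [CKL21], and also follows by applying [Dyk93] to a connected subset with three elements. Part (ii) is the description of the algebra generated by two free projections [Dyk93, Theorem 1.1].

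**2.1.4 Remark.** A $\mathrm{II}_1$ factor has no nonzero finite-dimensional representation. Hence, if $I$ is large, the unit of any $\mathrm{II}_1$ factor contained in $\mathrm{Mat}_n(M_I)$ lies below $z_I$. In particular $z_J\le z_I$ for large $J\subseteq I$.

**2.1.5 Lemma.** *Let $I,J\subseteq S$, let $d$ be the shortest element of $W_IdW_J$, and put $K=\{s\in I\cap J: d\in W_{\{s\}^\perp}\}$. Then*

$$E_J(T_d^*aT_d)=E_K(a)\qquad(a\in M_I).$$

*Proof.* By Kilmoyer's theorem [AB08, Lemma 2.25], the group $W_I\cap dW_Jd^{-1}$ is generated by $I\cap dJd^{-1}$. In a right-angled group, distinct generators are not conjugate and the centralizer of $s$ is $\langle s\rangle\times W_{\{s\}^\perp}$. Since $d$ is shortest, it follows that $I\cap dJd^{-1}=K$.

For $u\in W_I$ and $v\in W_J$ we have $T_uT_d=T_{ud}$ and $T_dT_v=T_{dv}$. The coefficient of $T_v$ in $T_d^*T_uT_d$ is therefore $1$ if $ud=dv$, that is, if $u=v\in W_K$, and is $0$ otherwise. ∎

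**2.1.6 Corollary.** *If $I\subsetneq J$ and $e\in\mathbb M(M_I)$ is a nonzero projection, then $e\,\mathbb M(M_J)\,e\not\subseteq\mathbb M(M_I)$.*

*Proof.* Take $t\in J-I$ and let $T_t$ act diagonally. The element $x=eT_te$ satisfies $E_I(x)=0$. The lemma with $d=t$ gives $\|x\|_2^2=\mathrm{Tr}(eE_K(e))=\|E_K(e)\|_2^2>0$. ∎

### 2.2 The support of an embedding

In this section $Q$ denotes a finite factor with separable predual.

**2.2.1 Definition.** An **embedding of $Q$ over $M_I$** is a nonzero normal $*$-homomorphism $\theta:Q\to\mathrm{Mat}_n(M_I)$, not necessarily unital. We put $\dim\theta=\mathrm{Tr}\,\theta(1)$. For embeddings $\theta,\theta'$ over $M_J$ let

$$\mathrm{Hom}_J(\theta,\theta')=\{y\in\theta(1)\mathbb M(M_J)\theta'(1):\ \theta(x)y=y\theta'(x)\ \ \forall x\in Q\},$$

and $\mathrm{End}_J(\theta)=\mathrm{Hom}_J(\theta,\theta)$. The two embeddings are **equivalent over $M_J$** if this space contains a partial isometry with left support $\theta(1)$ and right support $\theta'(1)$.

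An embedding $\theta$ over $M_I$ is **$I$-full** if there are unitaries $u_k\in Q$ such that

$$\|E_K(a\,\theta(u_k)\,b)\|_2\longrightarrow0\qquad\text{for all }K\subsetneq I\text{ and }a,b\in\mathbb M(M_I).\tag{2.2.1}$$

**2.2.2 Remark.**

(i) Cutting an $I$-full embedding by a nonzero projection of $\mathrm{End}_I(\theta)$ gives an $I$-full embedding.

(ii) A nonzero space $\mathrm{Hom}_J(\theta,\theta')$ contains a nonzero partial isometry $v$, by polar decomposition. Conjugation by $v$ identifies the corners of $\mathrm{End}_J(\theta)$ and $\mathrm{End}_J(\theta')$ at $vv^*$ and $v^*v$.

(iii) If $\theta$ is an embedding over $M_I$ and $r\in\mathbb M(M_{I^\perp})$ is a nonzero projection, then $\theta\otimes r:x\mapsto\theta(x)\otimes r$ is an embedding over $M_{I\cup I^\perp}$. It is a direct summand of a finite multiple of $\theta$. Passing to a nonzero block of a matrix, we see that $\mathrm{Hom}_S(\theta\otimes r,\theta')\ne0$ implies $\mathrm{Hom}_S(\theta,\theta')\neq0$.

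We use Popa's intertwining theorem in its version for a finite family of subalgebras.

**2.2.3 Theorem** ([Pop06, Theorem 2.1, Corollary 2.3], [Vae08, Remark 3.3]). *If an embedding $\theta$ over $M_I$ is not $I$-full, then there are $K\subsetneq I$ and an embedding $\theta'$ over $M_K$ with $\mathrm{Hom}_I(\theta,\theta')\neq0$.*

**2.2.4 Lemma.** *For every embedding $\phi$ over $M_J$ there are $I\subseteq J$ and an $I$-full embedding $\theta$ with $\mathrm{Hom}_J(\phi,\theta)\ne0$. If $\phi$ is not $J$-full, one can take $I\neq J$.*

*Proof.* Choose $I\subseteq J$ minimal such that some embedding $\theta$ over $M_I$ admits a nonzero $y\in\mathrm{Hom}_J(\phi,\theta)$. By theorem 2.2.3, $I\ne J$ if $\phi$ is not $J$-full.

The element $h=E_I(y^*y)$ lies in $\mathrm{End}_I(\theta)$, and after cutting $\theta$ we may assume that its support is $\theta(1)$. If $\theta$ were not $I$-full, there would be a nonzero $w\in\mathrm{Hom}_I(\theta,\theta')$ with $\theta'$ over $M_K$ and $K\subsetneq I$. Then $E_I(w^*y^*yw)=w^*hw\neq0$, so $yw\neq0$. This contradicts the minimality of $I$. ∎

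**2.2.5 Lemma.** *Let $\theta$ be $I$-full and let $\theta'$ be an embedding over $M_J$.*

(i) *If $\mathrm{Hom}_S(\theta,\theta')\neq0$, then $I\subseteq J$. If moreover $I=J$, then $\mathrm{Hom}_I(\theta,\theta')\neq0$.*

(ii) *For $I\subseteq L\subseteq S$ we have $\mathrm{End}_L(\theta)=\mathrm{End}_I(\theta)\,\bar\otimes\,M_{I^\perp\cap L}$.*

*Proof.* We may assume that all matrices have size $n$. The space $L^2(\mathrm{Mat}_n(M))$ is the orthogonal sum of the subspaces $\mathcal H_d=\mathrm{Mat}_n\otimes\ell^2(W_IdW_J)$, where $d$ runs over the shortest double coset representatives. Each $\mathcal H_d$ is the closed span of the elements $aT_db$ with $a\in\mathrm{Mat}_n(M_I)$ and $b\in\mathrm{Mat}_n(M_J)$. It is preserved by the contractions $U_k:\xi\mapsto\theta(u_k)\xi\,\theta'(u_k)^*$.

With $K$ as in lemma 2.1.5,

$$\langle U_k(aT_db),a'T_db'\rangle=\mathrm{Tr}\big(b'^*E_K(a'^*\theta(u_k)a)\,b\,\theta'(u_k)^*\big).$$

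Hence $U_k\to0$ weakly on $\mathcal H_d$ unless $K=I$, that is, unless $I\subseteq J$ and $d\in W_{I^\perp}$.

An element $y\in\mathrm{Hom}_S(\theta,\theta')$ is fixed by all $U_k$, so it has components only for such $d$. This proves the first claim. If $I=J$, it shows that $y\in\mathrm{Mat}_n(M_I)\bar\otimes M_{I^\perp}$. The remaining claims follow by applying slice maps to the second tensor factor. ∎

**2.2.6 Proposition/Definition.** *If $\mathrm{End}_S(\phi)$ is a factor, there is exactly one $I\subseteq S$ such that $\mathrm{Hom}_S(\phi,\theta)\neq0$ for some $I$-full $\theta$. It is called the **support** of $\phi$.*

*Proof.* Existence is lemma 2.2.4. Let $0\ne y_i\in\mathrm{Hom}_S(\phi,\theta_i)$ with $\theta_i$ being $I_i$-full, for $i=1,2$. By factoriality there is $x\in\mathrm{End}_S(\phi)$ with $y_1^*xy_2\neq0$. Lemma 2.2.5(i), applied to this intertwiner and to its adjoint, gives $I_1=I_2$. ∎

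### 2.3 Commutants of full embeddings

The purpose of this section is to control the first tensor factor in lemma 2.2.5(ii).

Let $\lambda_s$ and $\rho_s$ be left and right translation by $s$ on $\ell^2(W)$. Let $\chi_s$ and $\chi'_s$ be multiplication by the indicator functions of $\{w:\ell(sw)<\ell(w)\}$ and $\{w:\ell(ws)<\ell(w)\}$. Left and right multiplication by $T_s$ are the operators

$$T_s=\lambda_s+c_s\chi_s,\qquad T'_s=\rho_s+c_s\chi'_s.\tag{2.3.1}$$

Let $\mathfrak D$ be the $C^*$-algebra generated by all $\lambda_s$ and $\chi_s$. The translates of the $\chi_s$ generate $C(\overline W)$, where $\overline W$ is the combinatorial compactification of $W$. The action of $W$ on $\overline W$ is amenable ([Léc10], [Kli23]). Being a quotient of $C(\overline W)\rtimes W$, the algebra $\mathfrak D$ is therefore *nuclear*.

**2.3.1 Theorem.** *If $\theta$ is $I$-full, then $\mathrm{End}_I(\theta)$ is amenable.*

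*Proof.* We may assume $I=S\neq\emptyset$. Put $x_k=\theta(u_k)\in\mathrm{Mat}_n(M)$.

Call a bounded sequence $(\xi_k)$ in $\ell^2(W)$ *escaping* if $\|1_X\xi_k\|\to0$ for every set $X=gW_Kh$ with $K\subsetneq S$ and $g,h\in W$. We claim that all sequences of the form $\xi_k=a(x_k)_{ij}b$ with $a,b\in M$ are escaping. For $X=W_K$ the required convergence is (2.2.1). Suppose it holds for a set $X$ and all sequences of this form. Then

$$1_X\lambda_s\xi_k=1_XT_s\xi_k-c_s\chi_s1_X\xi_k\longrightarrow0,$$

so it holds for $sX$. Using $T'_s$, it holds for $Xs$ as well, and the claim follows by induction.

Escaping sequences are preserved by $\lambda_s$, $\rho_s$ and diagonal operators. By (2.3.1), the commutators $[\lambda_s,T'_t]$ and $[\chi_s,T'_t]$ kill $\delta_w$ unless $sw=wt$. This condition forces $s=t$ and $w\in W_{\{s\}^\perp}\cup sW_{\{s\}^\perp}$. Hence *these commutators map escaping sequences to null sequences*.

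Let $\mathcal H_0=L^2(\mathrm{Mat}_n(M))$, and let $\mathfrak A=\mathrm{Mat}_n(C^*(T_s:s\in S))$. Consider the $C^*$-algebra generated on $\mathcal H_0$ by the left action of $\mathrm{Mat}_n(\mathfrak D)$ and the right action of $\mathfrak A$. Let $(\pi,\mathcal H,\xi)$ be its GNS representation for the positive functional

$$Y\longmapsto\lim_k\langle Yx_k,x_k\rangle,$$

the limit being taken along a free ultrafilter. By the previous paragraph, the actions of $\mathrm{Mat}_n(\mathfrak D)$ and $\mathfrak A$ on $\mathcal H$ commute.

For $D\in\mathrm{Mat}_n(\mathfrak D)$ and $b_0,b\in\mathfrak A$ we thus have

$$\|D\xi b_0b\|\le\|D\|\,\|b_0\|\,\|b\|_2.$$

So the right action on $\mathcal H$ extends normally to $\mathrm{Mat}_n(M)$. In the same way, the left action of $\mathfrak A$ on $\mathcal K=\overline{\mathrm{span}}\,\mathfrak A\xi\mathfrak A$ extends normally. The identity

$$\langle a\xi b,\xi\rangle=\lim_k\mathrm{Tr}(x_k^*ax_kb)$$

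extends from $\mathfrak A$ to all $a,b\in\mathrm{Mat}_n(M)$, since both sides are bounded by $\|a\|_2\|b\|_2$. For $y\in R:=\mathrm{End}_S(\theta)$ we obtain

$$\|y\xi-\xi y\|=\lim_k\|yx_k-x_ky\|_2=0.$$

Since $\mathfrak D$ is nuclear, the commutant $\pi(\mathrm{Mat}_n(\mathfrak D))'$ is injective. The right action of $\mathrm{Mat}_n(M)$ on $\mathcal H$ takes values in it. Regarding the source of this action as the algebra of right multiplications $b^{\rm op}$ on $\mathcal H_0$, we can extend it to a unital completely positive map on $B(\mathcal H_0)$. Compressing to $\mathcal K$ gives a unital completely positive map $\Psi:B(\mathcal H_0)\to B(\mathcal K)$. It is bimodular over the right multiplications. Its image commutes with the left action of $\mathfrak A$, and therefore with that of $\mathrm{Mat}_n(M)$.

Put $\psi(Y)=\langle\Psi(Y)\xi,\xi\rangle$. For $y\in R$,

$$\psi(Yy^{\rm op})=\langle\Psi(Y)y\xi,\xi\rangle=\langle\Psi(Y)\xi,y^*\xi\rangle=\langle\Psi(Y)\xi,\xi y^*\rangle=\psi(y^{\rm op}Y),$$

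and $\psi(y^{\rm op})=\mathrm{Tr}(y)$. Thus $R^{\rm op}$ has a hypertrace extending a faithful normal trace, and $R$ is amenable [Con76]. ∎

Recall that a $\mathrm{II}_1$ factor is *prime* if it is not a tensor product of two $\mathrm{II}_1$ factors. Primeness passes to amplifications, and prime factors are non-amenable by [Con76]. Primeness of graph products is studied in [BCC24]; the case we need has a short proof.

**2.3.2 Corollary.** *Let $A$ be large, let $f\in\mathbb M(M_Az_A)$ be a nonzero projection, and let $N=f\mathbb M(M_A)f$. Then $N$ is prime and its inclusion is $A$-full. In particular,*

$$N'\cap f\mathbb M(M_L)f=f\otimes M_{A^\perp\cap L}\qquad(A\subseteq L\subseteq S).\tag{2.3.2}$$

*Proof.* If one of the two assertions fails, then $N=Q\bar\otimes Q_1$ with $Q$ a $\mathrm{II}_1$ factor, where either

- $Q_1=\mathbb C$ and the inclusion $\iota$ of $Q$ is not $A$-full, or
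- $Q_1$ is a non-amenable $\mathrm{II}_1$ factor.

Lemma 2.2.4 gives $I\subseteq A$, an $I$-full $\theta$, and a nonzero partial isometry $v\in\mathrm{Hom}_A(\iota,\theta)$. We have $I\ne\emptyset$ because $Q$ is of type $\mathrm{II}_1$. In the first case we may take $I\neq A$. In the second case $I\neq A$ by theorem 2.3.1, because $v^*Q_1v$ is a non-amenable corner of $\mathrm{End}_A(\theta)$.

Hence $J=I\cup(I^\perp\cap A)$ is a proper subset of $A$. By lemma 2.2.5(ii), $\mathrm{End}_A(\theta)\subseteq\mathbb M(M_J)$. In particular $e=v^*v\in\mathbb M(M_J)$. The corner $e\mathbb M(M_A)e=v^*Nv$ is the weakly closed span of the elements

$$v^*xx_1v=\theta(x)\,v^*x_1v\qquad(x\in Q,\ x_1\in Q_1),$$

all of which lie in $\mathbb M(M_J)$. This contradicts corollary 2.1.6.

Formula (2.3.2) now follows from lemma 2.2.5(ii). ∎

## 3 Closed factors

From now on $S$ is large and $F=\mathcal F_q(W)=Mz_S$. Two $\mathrm{II}_1$ factors are *stably isomorphic* if their tensor products with $B(\ell^2)$ are isomorphic.

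### 3.1 Closed factors and parabolic subalgebras

The following notions depend only on the algebra $F^\infty=F\bar\otimes B(\ell^2)$, and are therefore preserved by stable isomorphisms.

**3.1.1 Definition.** Let $p\in F^\infty$ be a finite projection. For a subalgebra $N\subseteq pF^\infty p$ with unit $p$, write $N^c=N'\cap pF^\infty p$.

(i) A **closed factor** is a prime $\mathrm{II}_1$ factor $N$ of this kind with $N^{cc}=N$.

(ii) For closed factors $P,N$ we write $P\preceq N$ if there are an embedding $\theta:P\to\mathrm{Mat}_m(N)$ and a nonzero row $y=1_P\,y\,\theta(1)$ with entries in $F^\infty$ such that $xy=y\theta(x)$ for all $x\in P$.

(iii) A **fork** is a pair $P\subseteq N$ of closed factors with the same unit such that $P'\cap N$ is two-dimensional. Its **ratio**, defined up to inversion, is the quotient of the traces of the two minimal projections of $P'\cap N$.

**3.1.2 Remark.** Every finite projection of $F^\infty$ is equivalent to one in $\mathbb M(F)$, so we may regard closed factors as contained in $\mathbb M(M)$. If $N$ is closed, then $N^c$ is a factor, its center being $N^c\cap N^{cc}=N^c\cap N$. Hence the inclusion of $N$ has a support, which we denote by $\mathrm{supp}\,N$.

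**3.1.3 Proposition.** *Let $N$ be a closed factor. Then $A=\mathrm{supp}\,N$ is large, and the inclusion of $N$ is equivalent over $M$ to $\phi\otimes r$, where*

$$\phi:N\xrightarrow{\ \sim\ }f\mathbb M(M_A)f$$

*is an isomorphism and $f\in\mathbb M(M_Az_A)$, $r\in\mathbb M(M_{A^\perp})$ are projections. If $A\neq S$, then $r\mathbb M(M_{A^\perp})r$ is a $\mathrm{II}_1$ factor.*

*Proof.* Let $\iota$ be the inclusion of the factor $N^c$, so that $\mathrm{End}_S(\iota)=N$. Choose an $I$-full $\theta$ and a nonzero partial isometry $v\in\mathrm{Hom}_S(\iota,\theta)$. Then $v^*Nv$ is a corner of

$$\mathrm{End}_S(\theta)=R\,\bar\otimes\,M_{J_1}\bar\otimes\cdots\bar\otimes\,M_{J_l},$$

where $R=\mathrm{End}_I(\theta)$ and $J_1,\dots,J_l$ are the connected components of $I^\perp$.

As this corner is a factor, the central support of $v^*v$ is a minimal central projection. The summand it cuts out is a tensor product of factorial summands of $R,M_{J_1},\dots,M_{J_l}$, and it is an amplification of $N$. Since $N$ is prime, exactly one of these summands is of type $\mathrm{II}_1$, and that one is non-amenable. By theorems 2.3.1 and 2.1.3, it equals $M_Az_A$ for a large component $A$ of $I^\perp$.

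Let $r\in\mathbb M(M_{A^\perp})$ be a tensor product of minimal projections of the other summands. The corner of $\mathrm{End}_S(\theta)$ at $z_A\otimes r$ is $M_Az_A\otimes r$. After multiplying $v$ on the right by a partial isometry of $\mathrm{End}_S(\theta)$, we may assume $0\neq v^*v\le z_A\otimes r$.

Choose partial isometries $n_1,\dots,n_m\in N$ with $\sum n_jn_j^*=1_N$ and $n_j^*n_j\le vv^*$. The row $V=(n_1v,\dots,n_mv)$ satisfies $VV^*=1_N$, and $V^*NV$ is a corner of $\mathrm{Mat}_m(M_Az_A)\otimes r$. This defines $\phi$ and $f$. By corollary 2.3.2, $\phi$ is $A$-full, so $A=\mathrm{supp}\,N$.

By (2.3.2), the factor $N^c$ is identified with $f\otimes r\mathbb M(M_{A^\perp})r$. Suppose it is finite-dimensional, and let $e$ be a minimal projection in it. As $N=N^{cc}$, we get

$$e\mathbb M(M)e=(\phi(N)\otimes r)e\subseteq\mathbb M(M_{A\cup A^\perp}).$$

Corollary 2.1.6 gives $A\cup A^\perp=S$. Since $S$ is connected, $A=S$. ∎

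**3.1.4 Corollary.** *Let $P,N$ be closed factors with supports $B,C$.*

(i) *If $P\preceq N$, then $B\subseteq C$.*

(ii) *If $B\subseteq C$ and $B^\perp$ is large, then $P\preceq N$.*

*Proof.* Write the two inclusions as $\phi_P\otimes r_P$ and $\phi_N\otimes r_N$. Up to equivalence, the embeddings of $P$ into matrices over $N$ are the $\theta\otimes r_N$ with $\theta$ an embedding over $M_C$. Here we use remark 2.1.4 and the fact that $M_Cz_C$ is a factor. Thus (i) follows from remark 2.2.2(iii) and lemma 2.2.5(i).

For (ii), take $\theta=\phi_P$. Both $r_P$ and $r_N$ lie in $\mathbb M(M_{B^\perp})$. Since $B\neq S$, proposition 3.1.3 and remark 2.1.4 give $r_P\le z_{B^\perp}$. For the same reason $r_N\le z_{B^\perp}$ if $C\ne S$, while $r_N$ is a scalar matrix if $C=S$. In either case there is a nonzero $y\in r_P\mathbb M(M_{B^\perp})r_N$, and $\phi_P(1)\otimes y$ is the required intertwiner. ∎

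**3.1.5 Definition.** A subset $A\subseteq S$ is **closed** if $A$ and $A^\perp$ are large and $A^{\perp\perp}=A$.

**3.1.6 Lemma.** *Let $A$ be closed, and let $f\in M_Az_A$ and $r\in M_{A^\perp}z_{A^\perp}$ be nonzero projections. Then $fM_Af\otimes r$ is a closed factor with support $A$.*

*Proof.* By (2.3.2) for $A$ and for $A^\perp$, the algebras $fM_Af\otimes r$ and $f\otimes rM_{A^\perp}r$ are each other's relative commutants. Corollary 2.3.2 gives primeness and the support. ∎

### 3.2 The ratio of a fork

We first show that the parameters occur as ratios, and then determine all ratios that can occur.

**3.2.1 Lemma.** *Let $B\subseteq C$ be closed subsets with $B^\perp\cap C=\{s\}$. Then there is a fork with supports $B,C$ and ratio $q_s$.*

*Proof.* Put $D=C^\perp$. Then $D\subseteq B^\perp$, and remark 2.1.4 gives $z_B\le z_C$ and $z_D\le z_{B^\perp}$. By lemma 3.1.6,

$$P=M_Bz_B\otimes z_D\ \subseteq\ N=z_BM_Cz_B\otimes z_D$$

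are closed factors with supports $B$ and $C$. By (2.3.2), $P'\cap N=z_B\otimes M_{\{s\}}\otimes z_D$. The trace on $M_B\bar\otimes M_{\{s\}}\bar\otimes M_D$ is the product trace, so the ratio is $q_s$. ∎

**3.2.2 Theorem.** *Let $P\subseteq N$ be a fork with supports $B,C$. Then its ratio is $\tau(a_1)/\tau(a_2)$ for two inequivalent minimal projections $a_1,a_2$ of $M_{B^\perp\cap C}$.*

*Proof.* Write the inclusion of $N$ as $\phi\otimes r$. Let $e_1,e_2$ be the minimal projections of $P'\cap N$, and define embeddings of $P$ over $M_C$ by $\phi_i(x)=\phi(xe_i)$. Since $\phi(N)$ is a corner of $\mathbb M(M_C)$,

$$\mathrm{End}_C(\phi_i)=\mathbb C,\qquad\mathrm{Hom}_C(\phi_1,\phi_2)=0.$$

By uniqueness of the trace on $N$, the ratio of the fork is $\dim\phi_1/\dim\phi_2$. As $P^c$ is a factor, $e_1P^ce_2\neq0$. By remark 2.2.2(iii), this gives

$$\mathrm{Hom}_S(\phi_1,\phi_2)\neq0.\tag{3.2.1}$$

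By lemma 2.2.4 there are $B_i\subseteq C$ and $B_i$-full embeddings $\theta_i$ with $\mathrm{Hom}_C(\phi_i,\theta_i)\neq0$. Since $\mathrm{End}_C(\phi_i)=\mathbb C$, the embedding $\phi_i$ is equivalent over $M_C$ to the cut of $\theta_i$ by a minimal projection of

$$\mathrm{End}_C(\theta_i)=\mathrm{End}_{B_i}(\theta_i)\,\bar\otimes\,M_{B_i^\perp\cap C}.$$

A minimal projection of a tensor product is equivalent to a tensor product of minimal projections. After cutting $\theta_i$, we may therefore assume that $\mathrm{End}_{B_i}(\theta_i)=\mathbb C$ and that $\phi_i$ is equivalent over $M_C$ to $\theta_i\otimes a_i$, with $a_i$ a minimal projection of $M_{B_i^\perp\cap C}$.

The direct summand $\phi_i\otimes r$ of the inclusion of $P$ is equivalent to a direct summand of a multiple of $\theta_i$. Hence $B_1=B_2=B$, by proposition 2.2.6.

By (3.2.1) we have $\mathrm{Hom}_S(\theta_1,\theta_2)\neq0$, and lemma 2.2.5(i) gives $\mathrm{Hom}_B(\theta_1,\theta_2)\neq0$. Both embeddings have only scalar endomorphisms over $M_B$, so they are equivalent over $M_B$. In particular $\dim\theta_1=\dim\theta_2$, and

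$$\frac{\dim\phi_1}{\dim\phi_2}=\frac{\dim\theta_1\cdot\tau(a_1)}{\dim\theta_2\cdot\tau(a_2)}=\frac{\tau(a_1)}{\tau(a_2)}.$$

If $a_1$ and $a_2$ were equivalent, then $\phi_1$ and $\phi_2$ would be equivalent over $M_C$, which they are not. ∎

### 3.3 Constant parameters

In this section all $q_s$ are equal to a single number $q>0$.

**3.3.1 Corollary.** *The ratio of every fork of $\mathcal F_q(W)$ lies in $q^{\mathbb Z}$.*

*Proof.* The algebra $M_{B^\perp\cap C}$ is the tensor product of the algebras of the connected components of $B^\perp\cap C$. The trace of a minimal projection is therefore a product of traces of minimal projections of these. By theorem 2.1.3, a component with at least two elements contributes the same number to $\tau(a_1)$ and to $\tau(a_2)$. A component with one element contributes $1$ or $q^{\pm1}$ to their quotient. ∎

**3.3.2 Theorem.** *Suppose that $S$ is large and contains closed subsets $B\subseteq C$ with $\#(B^\perp\cap C)=1$. Then $\mathcal F_q(W)$ and $\mathcal F_{q'}(W)$ are stably isomorphic if and only if $q'=q^{\pm1}$.*

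*Proof.* If the factors are stably isomorphic, lemma 3.2.1 and corollary 3.3.1 give $q\in q'^{\,\mathbb Z}$ and $q'\in q^{\mathbb Z}$. Hence $q'=q^{\pm1}$.

For the converse we allow arbitrary parameters. Let $\varepsilon:W\to\{\pm1\}$ be a character. The unitary $\delta_w\mapsto\varepsilon(w)\delta_w$ conjugates $\lambda_s+c_s\chi_s$ to $\varepsilon(s)\big(\lambda_s+\varepsilon(s)c_s\chi_s\big)$. Inverting $q_s$ changes the sign of $c_s$, so

$$\mathcal N_{(q_s)_s}(W)\cong\mathcal N_{(q_s^{\varepsilon(s)})_s}(W).\tag{3.3.1}$$

Every choice of signs $\varepsilon(s)$ defines a character. ∎

**3.3.3 Example.** Let $S=B\sqcup D\sqcup\{s,t,u\}$ with $\#B=\#D=3$. Impose exactly the following commutation relations:

- every element of $B$ commutes with every element of $D\cup\{s,u\}$;
- every element of $D$ commutes with every element of $B\cup\{s,t\}$.

Put $C=B\cup\{s,t\}$. Then

$$B^\perp=D\cup\{s,u\},\qquad B^{\perp\perp}=B,\qquad C^\perp=D,\qquad C^{\perp\perp}=C,\qquad B^\perp\cap C=\{s\}.$$

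The sets $B$ and $D$ are triangles in the Coxeter graph. The vertex $t$ is joined to all other vertices of $C$, the vertex $u$ is joined to all other vertices of $B^\perp$, and $t$ is joined to $u$. So $S$ is large and $B,C$ are closed.

The factors $\mathcal F_q(W)$ with $q\geq1$ are therefore pairwise not stably isomorphic. For $q$ in a neighbourhood of $1$, the algebra $\mathcal N_q(W)$ is itself a factor [Gar16], and it is isomorphic to $L(W)$ only for $q=1$.

### 3.4 The classification for generic Coxeter groups

We return to arbitrary parameters and prove the main theorem.

**3.4.1 Definition.** A right-angled system $(W,S)$ is **generic** if for all disjoint $X,Y\subseteq S$ with $\#X+\#Y\le10$ there is a generator outside $X\cup Y$ that commutes with every element of $X$ and with no element of $Y$.

By the union bound, the proportion of non-generic systems among all right-angled systems on $n>10$ given generators is at most $(2n)^{10}(1-2^{-10})^{n-10}$. This tends to $0$ as $n\to\infty$. In a generic system any two generators have a common neighbour in the Coxeter graph, so $S$ is large.

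**3.4.2 Theorem.** *Let $(W,S)$ and $(W',S')$ be generic, with parameters $q\in\mathbb R_{>0}^S$ and $q'\in\mathbb R_{>0}^{S'}$. The following are equivalent.*

(i) *$\mathcal N_q(W)\cong\mathcal N_{q'}(W')$.*

(ii) *$\mathcal F_q(W)$ and $\mathcal F_{q'}(W')$ are stably isomorphic.*

(iii) *There is an isomorphism $\varphi:S\to S'$ of Coxeter graphs with $q'_{\varphi(s)}\in\{q_s,q_s^{-1}\}$ for all $s\in S$.*

*Proof.* The implication (iii)⇒(i) is (3.3.1), and (i)⇒(ii) is clear. Assume (ii), and fix a stable isomorphism $\alpha$.

Let $\mathcal C$ be the family of large subsets of $S$ with at most eight elements, and define $\mathcal C'$ in the same way. Every $A\in\mathcal C$ is closed. Indeed, $A^\perp$ has at least three elements, and any two of them have a common neighbour in $A^\perp$, so $A^\perp$ is large. Moreover, every $t\notin A$ has a neighbour in $A^\perp$, so $A^{\perp\perp}=A$. By lemma 3.1.6, every $A\in\mathcal C$ is the support of a closed factor.

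Define the *height* of a closed factor $N$ as the supremum of the lengths $m$ of chains of closed factors

$$N_1\preceq\dots\preceq N_m=N\qquad\text{with }N_{i+1}\not\preceq N_i.$$

By corollary 3.1.4, the relation $P\preceq N$ implies inclusion of supports, and is equivalent to it when $\mathrm{supp}\,P\in\mathcal C$. A large set can be built from a connected triple by adding one vertex at a time, keeping it connected. Hence the height of $N$ is $\#\,\mathrm{supp}\,N-2\le6$ if $\mathrm{supp}\,N\in\mathcal C$, and is at least $7$ otherwise.

Since $\alpha$ preserves $\preceq$ and heights, the rule $\mathrm{supp}\,N\mapsto\mathrm{supp}\,\alpha(N)$ is a well-defined bijection $\Phi:\mathcal C\to\mathcal C'$. It preserves cardinalities, and both $\Phi$ and $\Phi^{-1}$ preserve inclusions. By lemma 3.4.3 below, there is an isomorphism $\varphi$ of Coxeter graphs with $\Phi(A)=\varphi(A)$ whenever $\#A\le7$.

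Fix $s\in S$. By genericity, we can choose a set $B$ of three pairwise non-commuting generators in $\{s\}^\perp$, and a generator $t$ that commutes with no element of $B\cup\{s\}$. Put $C=B\cup\{s,t\}$. Then $B,C\in\mathcal C$ and $B^\perp\cap C=\{s\}$.

Lemma 3.2.1 gives a fork with supports $B,C$ and ratio $q_s$. Its image under $\alpha$ is a fork with the same ratio and with supports $\varphi(B),\varphi(C)$. Since $\varphi(B)^\perp\cap\varphi(C)=\{\varphi(s)\}$, theorem 3.2.2 shows that this ratio is $q'_{\varphi(s)}$ up to inversion. ∎

**3.4.3 Lemma.** *In the situation above, there is an isomorphism $\varphi:S\to S'$ of Coxeter graphs such that $\Phi(A)=\varphi(A)$ for all $A\in\mathcal C$ with $\#A\le7$.*

*Proof.* Fix $s\in S$. Call $A\in\mathcal C$ *admissible* if $s\notin A$ and $A\cup\{s\}\in\mathcal C$. For such $A$, let $\varphi_A(s)$ be the unique element of $\Phi(A\cup\{s\})-\Phi(A)$.

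Suppose $A\subseteq A_1$ are admissible. The set $\Phi(A\cup\{s\})$ is contained in $\Phi(A_1\cup\{s\})$ but not in $\Phi(A_1)$, whereas $\Phi(A)\subseteq\Phi(A_1)$. Hence $\varphi_A(s)=\varphi_{A_1}(s)$.

Admissible triples exist by genericity. Any two of them, $A$ and $A_1$, lie in the admissible set $A\cup A_1\cup\{x\}$, where $x$ is a common neighbour of all elements of $A\cup A_1\cup\{s\}$. So $\varphi(s):=\varphi_A(s)$ does not depend on the choice of an admissible triple $A$. The same construction for $\Phi^{-1}$ yields the inverse of $\varphi$.

Now let $s\in A\in\mathcal C$ with $\#A\le7$, and let $x$ be a common neighbour of all elements of $A$. The set $A_1=(A-\{s\})\cup\{x\}$ is admissible and contains an admissible triple. The set $\Phi(A)$ lies in $\Phi(A_1\cup\{s\})=\Phi(A_1)\cup\{\varphi(s)\}$ but not in $\Phi(A_1)$, so $\varphi(s)\in\Phi(A)$. Comparing cardinalities gives $\Phi(A)=\varphi(A)$. In particular, $\varphi$ and $\varphi^{-1}$ preserve connected triples.

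It remains to express commutation in terms of connected triples. We claim that distinct $s,t\in S$ commute if and only if there are distinct $x,y\notin\{s,t\}$ such that $\{s,x,y\}$ and $\{t,x,y\}$ are connected, while $\{s,t,x\}$ and $\{s,t,y\}$ are not.

If $s$ and $t$ commute, genericity provides $x,y$ such that $s,x,y,t$ is an induced path of the Coxeter graph, and these have the required property. If $s$ and $t$ do not commute, the last two conditions force $x$ and $y$ to commute with $s$, so that $\{s,x,y\}$ is not connected. This proves the claim, and hence $\varphi$ is an isomorphism of Coxeter graphs. ∎
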